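\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\Pp}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\bb}{\mathfrak b}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ima}{\operatorname{Im}}

\title[Finitely many obstructions for interval exchanges]{Which interval exchange transformations have finitely many cohomological obstructions?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the interval exchange transformations without connections whose smooth coboundaries have finite codimension. This answers, at the level of the cohomological equation, a question of Marmi, Moussa and Yoccoz. The criterion has two parts: the continuity intervals of the iterates must shrink polynomially, and the renormalisation of piecewise polynomials must satisfy a coherence estimate whose exponent is independent of the degree. For rotations the first part is enough. In higher genus it is not: we construct an interval exchange of \emph{bounded type} with infinitely many obstructions. It comes from a surface of genus three tiled by six squares, in a direction whose partial quotients are at most $5$.
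\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Obstructions to the cohomological equation}
Let $T$ be an interval exchange transformation (IET) of $[0,1)$. The \emph{cohomological equation}
\[
\delta u:=u\circ T-u=f
\]
is the linearization at $T$ of the conjugacy problem. Let $\C^\infty(T)$ be the space of functions which are smooth on the closure of each exchanged interval, and put
\[
\B^j(T):=\{f\in \C^\infty(T):\ f=\delta u\ \text{ for some } u\in \C^j[0,1]\}.
\]
For an irrational rotation, $\B^0(T)$ has finite codimension exactly when the rotation number is Diophantine.

In higher genus the theory begins with Forni \cite{Fo}, who found finitely many obstructions in almost every direction on any translation surface. Marmi, Moussa and Yoccoz \cite{MMY} gave an explicit sufficient condition, \emph{Roth type}. It combines a growth condition, a spectral gap and a coherence condition on the Rauzy--Veech cocycle. Later work gave H\"older solutions \cite{MY}, allowed vanishing Lyapunov exponents \cite{FMM}, and described the obstructions completely in the pseudo-Anosov case \cite{FGL,Fo2}. All of these are sufficient conditions.

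Among the open problems in \cite[\S1.2]{MMY3}, Marmi, Moussa and Yoccoz ask for an exact description, through renormalisation, of the IETs whose $\C^j$ conjugacy class has finite codimension. They also ask whether this set depends on $j$, and they point out that the answer is unknown even for the cohomological equation. We solve this linear problem. The non-linear problem is not treated here.

\subsection{A characterization by renormalisation}
Let $\Pp_n$ be the partition into continuity intervals of $T^n$, and let $\e_n$ be its mesh. Our Diophantine-like condition is
\begin{equation}\tag{D}
\e_n\le Cn^{-1/\tau}\qquad\text{for some } C,\tau\ge1\text{ and all } n\ge 1 .
\end{equation}
It places no lower bound on the lengths of the intervals.

Renormalising to the scale $\Pp_n$ defines a sequence of norms on a finite dimensional space $H_r$ of piecewise polynomials of degree at most $r$. We call $T$ \emph{coherent} if the decaying classes in $H_r$, and the quotient by them, are controlled with a polynomial loss \emph{whose exponent does not depend on $r$}. The precise statement is Definition~\ref{def:coh}.

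\begin{thma}[Characterization]
For an IET $T$ without connections, the following are equivalent:
\begin{itemize}
\item[(i)] $\B^0(T)$ has finite codimension in $\C^\infty(T)$;
\item[(ii)] $\B^j(T)$ has finite codimension for every $j$;
\item[(iii)] $\B^0(T)$ is closed in $\C^\infty(T)$;
\item[(iv)] there are $k$ and $C$ such that $\osc u\le C\|\delta u\|_{\C^k}$ for all $u\in\C^\infty[0,1]$;
\item[(v)] $T$ satisfies {\rm(D)} and is coherent.
\end{itemize}
In this case there is $r$ such that every piecewise $\C^{r+1}$ function can be written as $p+\delta u$, with $p$ piecewise polynomial of degree at most $r$ and $u$ H\"older of exponent $1/2$.
\end{thma}

Condition (iii) is stability in the sense of Katok \cite{Ka}. We renormalise with the partitions $\Pp_n$ instead of Rauzy--Veech towers, because this requires no control of the return times to a single interval.

\subsection{A counterexample of bounded type}
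An IET has \emph{bounded type} if all intervals of $\Pp_n$ have length between $1/(Cn)$ and $C/n$, for all $n$. This is the strongest of the usual Diophantine conditions. By analogy with rotations, one might expect it to imply coherence.

Let $\K$ be the Cantor set of numbers $\alpha\in(0,1)$ whose continued fraction expansion is a concatenation of the two blocks
\[
\beta=(2,3),\qquad \gamma=(1,5,4).
\]
In \S\ref{sec:surface} we describe a surface of genus three tiled by six squares. We let $T_\alpha$ be the return map of its flow of slope $\alpha$ to a diagonal of one square.

\begin{thmb}[Bounded type is not sufficient]
For every $\alpha\in\K$, the map $T_\alpha$ is an IET of seven intervals, without connections and of bounded type. For a residual set of $\alpha\in\K$, the space $\B^0(T_\alpha)$ has infinite codimension.
\end{thmb}

By Theorem~A these maps behave like Liouville rotations: there are smooth functions $u_n$ with $\osc u_n=1$ and $\delta u_n\to0$ in $\C^\infty(T_\alpha)$. The flow of the same slope on the torus has a single obstruction, so finite codimension does not lift to finite branched covers. Bounded type maps have bounded positive Rauzy--Veech matrices \cite{KM,HMU}, and therefore satisfy the first two Roth type conditions. Hence the third condition cannot be dropped from the theorem of \cite{MMY}.

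\subsection{On the proof strategy and related results}
Ghazouani and Ulcigrai \cite{GU} deduce the H\"older regularity of the derivative of a conjugacy from decay under renormalisation. They control \emph{broken Birkhoff sums}, which pass from one orbit to a neighbouring one, and they approximate arbitrary points by points of a distinguished orbit. Following them, we deduce H\"older regularity from decay in \S\ref{sec:holder}, working with polynomials of arbitrary degree. Our jumps summed along a separatrix resemble their broken sums, and the separatrices resemble their distinguished orbit. What matters is that the loss does not grow with the degree (Lemma~\ref{lem:osc}). The correction by a convergent series in \S\ref{sec:suff} follows \cite{MMY}, and our notion of coherence is modelled on theirs.

Theorem~B rests on a different mechanism. Along a periodic renormalisation orbit, polynomials of degree $j$ contribute eigenvalues $\mu^{\pm1}\lambda^{-j}$, as in \cite{FGL,Fo2}. When $\mu^2>\lambda$, consecutive degrees overlap. We show that exchanging the expanding and contracting directions then raises the order of the dominant obstruction by one, and that this can be repeated indefinitely. The computation uses jets of a twisted cocycle of the kind introduced in \cite{BS,Fo3}.

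\section{Background material}

\subsection{Interval exchange transformations}
Let $T$ be an irreducible, right continuous exchange of $d\ge2$ intervals of $I=[0,1)$. Denote its singular points by $x_{l,0}$, $1\le l<d$, and put $x_{l,i}:=T^{-i}x_{l,0}$. We assume that $T$ has no connections. Then $T$ is minimal \cite{Ke}, and the points $x_{l,i}$, $i\ge0$, are distinct and non-zero. The partition $\Pp_n$ is cut out by the $x_{l,i}$ with $i<n$, and $\Pp_0=\{I\}$. Thus $\e_n$ decreases to $0$, and $\e_n\ge1/(dn)$ for $n\geq1$.

Functions are complex valued, and $\osc u=\sup|u(x)-u(y)|$. Derivatives and $\C^k$ norms of piecewise smooth functions are taken interval by interval. We write $\C^k(T)$ for the functions which are $\C^k$ on the closure of each interval of $\Pp_1$. We write $\Gamma_r(n)$ for the functions which are polynomial of degree at most $r$ on each interval of $\Pp_n$, and $\Gamma_r:=\Gamma_r(1)$. Constants implied by $\lesssim$ may depend on $T$ and on degrees and orders of differentiability, but not on the scales $m,n$.

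\subsection{Jumps along separatrices}
Let $[g]_{l,i}$ be the jump of the $k$-jet of $g$ at $x_{l,i}$.

\begin{lemma}\label{lem:jump}
Let $n\ge1$ and $k\ge0$.
\begin{itemize}
\item[(a)] If $v$ is piecewise $\C^k$ on $\Pp_{n-1}$, then $\delta v$ is piecewise $\C^k$ on $\Pp_n$, and
$[v]_{l,i}=\sum_{i<h<n}[\delta v]_{l,h}$.
\item[(b)] If $g$ is piecewise $\C^k$ on $\Pp_n$, there is $v\in\Gamma_k(n-1)$ such that $g-\delta v\in\C^k(T)$ and $\|g-\delta v\|_{\C^k}\lesssim n^2\|g\|_{\C^k}$.
\end{itemize}
\end{lemma}
\begin{proof}
For $h\ge1$, the map $T$ is a translation near $x_{l,h}$. So $[\delta v]_{l,h}=[v]_{l,h-1}-[v]_{l,h}$, and (a) follows by summation. For (b), let $v$ vanish near $0$ and have the jumps $[v]_{l,i}=\sum_{i<h<n}[g]_{l,h}$. There are fewer than $dn$ of these, each of size $\lesssim n\|g\|_{\C^k}$.
\end{proof}

\subsection{Renormalised norms and coherence}
By Lemma~\ref{lem:jump}, the space
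\[
H_r:=\Gamma_r/\delta\Gamma_r(0)
\]
is identified by inclusion with $\Gamma_r(n)/\delta\Gamma_r(n-1)$, for every $n\ge1$. For $g$ piecewise $\C^r$ on $\Pp_n$ we set
\[
|g|_n:=\max_{0\le i\le r}\e_n^i\|D^ig\|_\infty,\qquad
\|g\|_n:=\inf_{v\in\Gamma_r(n-1)}|g-\delta v|_n .
\]
Both quantities are non-increasing in $n$, and $\|\cdot\|_n$ is a norm on $H_r$. We denote the associated distance by $\dist_n$.

\begin{definition}[Coherence]\label{def:coh}
We call $T$ \emph{coherent} if for every $\theta>0$ there is $N\geq0$ with the following property. For every large $r$ there are a subspace $E\subset H_r$ and a constant $C$ such that, for all $1\le m\le n$,
\begin{align}
\|p\|_n&\le Cm^Nn^{-\theta}\|p\|_m &&\text{for } p\in E,\tag{C1}\\
\dist_1(p,E)&\le Cm^N\dist_m(p,E)&&\text{for } p\in H_r.\tag{C2}
\end{align}
\end{definition}

\begin{remark}
Lemma~\ref{lem:jump}(b) gives $\|p\|_1\lesssim m^{r+2}\|p\|_m$. So (C1) and (C2) always hold with $N=r+2$ and $E=\{p:\sup_n n^\theta\|p\|_n<\infty\}$. The content of the definition is that $N$ is independent of $r$.
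\end{remark}

\subsection{Poincar\'e's theorem}\label{sec:poincare}
We will use the following form of Poincar\'e's theorem on recurrences \cite{MN}. Let $L_k$ be invertible matrices converging to a matrix $L$ whose eigenvalues have distinct moduli. If $y_0\neq0$ and $y_{k+1}=L_ky_k$, then the line $[y_k]$ converges to an eigenline of $L$, and $\|y_k\|^{1/k}$ converges to the modulus of the corresponding eigenvalue.

\section{Proof of the characterization}

\subsection{Outline of the proof}
In \S\ref{sec:soft} we show that (i)--(iv) are equivalent and imply (D). In \S\ref{sec:nec} we show that they imply coherence. The converse takes two steps. Decay of the renormalised norms produces a H\"older solution (\S\ref{sec:holder}), and coherence produces this decay after a polynomial correction (\S\ref{sec:suff}).

\subsection{Consequences of finite codimension}\label{sec:soft}

\begin{lemma}\label{lem:proj}
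Assume {\rm(i)} and let $j\ge0$. Then $\B^j(T)$ is closed and has finite codimension. There are $k\ge j$, $r_0$ and a linear map $\pi:\C^k(T)\to\Gamma_{r_0}$ such that $\pi^2=\pi$, $\pi\circ\delta=0$ on $\C^k[0,1]$, and every $f\in\C^k(T)$ satisfies
\[
f=\pi f+\delta u,\qquad \|\pi f\|_{\C^k}+\|u\|_{\C^j}\lesssim\|f\|_{\C^k}.
\]
\end{lemma}
\begin{proof}
Suppose $D^jf=\delta v$ with $v$ continuous, and let $u$ be a $j$-th primitive of $v$. Then $f-\delta u$ is piecewise polynomial of degree less than $j$. Hence $\B^j$ has finite codimension.

The pairs $(f,u)\in\C^\infty(T)\times\C^j[0,1]$ with $f=\delta u$ and $u(0)=0$ form a Fr\'echet space. By minimality it projects bijectively onto $\B^j$. Since the codimension is finite, the open mapping theorem shows that $\B^j$ is closed and that $f\mapsto u$ is continuous. Piecewise polynomials are dense, so $\B^j$ has a complement contained in some $\Gamma_{r_0}$. Let $\pi$ be the projection onto it along $\B^j$. Continuity gives the estimate for some $k$, and all the assertions extend to $\C^k$ by density.
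\end{proof}

Thus (i) is equivalent to (ii) and implies (iii). The same use of the open mapping theorem shows that (iii) implies (iv).

\begin{lemma}\label{lem:D}
Condition {\rm(iv)} implies {\rm(i)} and {\rm(D)}.
\end{lemma}
\begin{proof}
The inequality in (iv) extends to $u\in\C^k[0,1]$. So the closure $Z$ of $\delta\,\C^k[0,1]$ in $\C^k(T)$ consists of coboundaries of continuous functions.

Every $g\in\Gamma_{k+1}(n)\cap\C^k(T)$ is of the form $p+\delta v$ with $p\in\Gamma_{k+1}$ and $v\in\Gamma_{k+1}(n-1)$. By Lemma~\ref{lem:jump}(a), $v\in\C^k[0,1]$. Such functions $g$ are dense in $\C^k(T)$, as one sees by interpolating $D^kf$ linearly on $\Pp_n$. The closed space $Z+\Gamma_{k+1}$ is therefore all of $\C^k(T)$, which gives (i).

Next, choose a smooth function $\phi\ge0$, compactly supported in the interior of a longest interval of $\Pp_n$, with $\int\phi\ge\e_n/2$ and $\|\phi\|_{\C^k}\lesssim\e_n^{-k}$. The function $u=\frac1n\sum_{i=1}^n\phi\circ T^{-i}$ is smooth and vanishes at $0$, so $\osc u\ge\int u\ge\e_n/2$. On the other hand $\delta u=(\phi-\phi\circ T^{-n})/n$. Now (iv) gives $\e_n^{k+1}\lesssim1/n$.
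\end{proof}

\subsection{Necessity of coherence}\label{sec:nec}

\begin{proposition}\label{prop:nec}
Condition {\rm(i)} implies that $T$ is coherent.
\end{proposition}
\begin{proof}
We already know (D). Given $\theta$, take an integer $j\ge\theta\tau$, and let $k,r_0,\pi$ be given by Lemma~\ref{lem:proj}. For $r\ge\max(k,r_0)$ the map $\pi$ descends to $H_r$. Let $E$ be its kernel. We prove (C1) and (C2) with $N=k+2$.

Let $p\in\Gamma_r$, and choose a representative $g\in\Gamma_r(m)$ of its class with $|g|_m=\|p\|_m$. Then $\|g\|_{\C^k}\lesssim m^k\|p\|_m$. Lemma~\ref{lem:jump}(b) gives another representative $f\in\Gamma_r(m)\cap\C^k(T)$ with
\begin{equation}\label{eq:rep}
\|f\|_{\C^k}\lesssim m^N\|p\|_m,\qquad D^if=D^ig\quad\text{for } i>k .
\end{equation}
We have $p-f=\delta v$ with $v\in\Gamma_r(m-1)$, and $v\in\C^k[0,1]$ by Lemma~\ref{lem:jump}(a). Hence $\pi p=\pi f$, and
\[
\dist_1(p,E)\le\|\pi p\|_1\lesssim m^N\|p\|_m .
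\]
Applying this to all elements of $p+E$ gives (C2).

Suppose now that $p\in E$. Then $f=\delta u$ with $\|u\|_{\C^j}\lesssim m^N\|p\|_m$. Let $n\ge m$, and let $\tilde u\in\Gamma_{j-1}(n-1)$ be the Taylor approximation of $u$ on each interval of $\Pp_{n-1}$. We estimate $\e_n^i\|D^i(f-\delta\tilde u)\|_\infty$ in three ranges.
\begin{itemize}
\item For $i\le j$, Taylor's formula bounds it by a constant times $\e_{n-1}^j\|u\|_{\C^j}$.
\item For $j<i\le k$, it is at most $\e_n^j\|f\|_{\C^k}$.
\item For $i>k$, it is at most $(\e_n/\e_m)^j|g|_m$, by \eqref{eq:rep}.
\end{itemize}
Each bound is $\lesssim m^Nn^{-j/\tau}\|p\|_m$. This proves (C1).
\end{proof}

\subsection{H\"older solutions from decay under renormalisation}\label{sec:holder}
Throughout this subsection we assume (D). A \emph{window} of level $n$ is a subinterval of $I$ of length $\e_n$.

\begin{lemma}[Jumps in a window]\label{lem:window}
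Let $f\in\C^r(T)$, $v\in\Gamma_r(n-1)$ and $\eta=|f-\delta v|_n$. On each window of level $n$ there is a polynomial $P$ of degree at most $r$ with $|v-P|\lesssim n^2\eta$.
\end{lemma}
\begin{proof}
The function $f$ has no jumps at the points $x_{l,h}$ with $h\ge1$. By Lemma~\ref{lem:jump}(a), every jump of $D^iv$ is therefore at most $2n\eta\,\e_n^{-i}$. So crossing an endpoint of $\Pp_{n-1}$ changes the polynomial expression of $v$ by $O(n\eta)$ on the window. There are fewer than $dn$ endpoints.
\end{proof}

\begin{lemma}[Approximation along separatrices]\label{lem:osc}
Every $w\in\Gamma_r(n-1)$ satisfies $\osc w\lesssim n^{2+\tau}|\delta w|_n$.
\end{lemma}
\begin{proof}
Put $\eta=|\delta w|_n$ and $L=dr+1$. Fix a window of level $n$, and let $P$ be given by Lemma~\ref{lem:window} with $f=0$. By (D) there is $n'\lesssim n^\tau$ with $\e_{n'}\le\e_n/(3L)$. Divide the window into $L$ equal parts. The middle third of each part contains a point $x_{l,i}$ with $i<n'$, and at least $r+1$ of these $L$ points have the same index $l$.

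Following the orbit of such a point up to $x_{l,0}$, we get $|w(x_{l,i})-w(x_{l,0})|\le n'\eta$. So $P-w(x_{l,0})$ is $O((n^2+n^\tau)\eta)$ at $r+1$ points whose mutual distances are comparable to $\e_n$. By Lagrange interpolation, the same bound holds on the whole window. We conclude by covering $I$ with $O(n)$ overlapping windows.
\end{proof}

\begin{proposition}\label{prop:holder}
Let $f\in\C^r(T)$ satisfy $\|f\|_n=O(n^{-3-\tau})$ along the powers of $2$. Then $f=\delta u$ with $u$ H\"older of exponent $1/2$.
\end{proposition}
\begin{proof}
For $n$ a power of $2$, choose $v_n\in\Gamma_r(n-1)$ with $v_n(0)=0$ and $|f-\delta v_n|_n=O(n^{-3-\tau})$. Lemma~\ref{lem:osc} gives $\|v_{2n}-v_n\|_\infty=O(1/n)$. So $v_n$ converges to a function $u$ with $\delta u=f$ and $\|u-v_n\|_\infty=O(1/n)$.

By Lemma~\ref{lem:window}, on each window of level $n$ the function $u$ is within $O(1/n)$ of a polynomial of degree at most $r$. This polynomial is uniformly bounded on the window, so its derivative there is $O(1/\e_n)=O(n)$. Therefore $|u(x)-u(y)|=O(n|x-y|+1/n)$ whenever $|x-y|<\e_n$. Take $n$ comparable to $|x-y|^{-1/2}$.
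\end{proof}

\subsection{Sufficiency}\label{sec:suff}

\begin{proof}[Proof of Theorem A]
It remains to show that (v) implies the last assertion of the theorem, which in turn implies (i). Put $\theta=3+\tau$ and take $N$ from Definition~\ref{def:coh}. Choose $r$ large, with $a:=(r+1)/\tau>2N+\theta$, and let $E$ be the corresponding subspace. Below, $m$ and $n$ are powers of $2$.

Let $f\in\C^{r+1}(T)$, and let $p_m\in H_r$ be the class of its Taylor approximation of degree $r$ on $\Pp_m$. Then $\|f-p_m\|_m=O(m^{-a})$. For $m\ge2$, the increment $e_m=p_m-p_{m/2}$ also satisfies $\|e_m\|_m=O(m^{-a})$. By (C2) we can write
\[
e_m=e_m'+e_m'',\qquad e_m'\in E,\qquad \|e_m''\|_1=O(m^{N-a}).
\]
It follows that $\|e'_m\|_m=O(m^{N-a})$. By (C1), $\|e_m'\|_n=O(m^{2N-a}n^{-\theta})$ for $n\ge m$.

Set $p=p_1+\sum_me_m''\in H_r$. Then
\[
f-p=(f-p_n)+\sum_{m\le n}e_m'-\sum_{m>n}e_m'',
\]
and each of the three terms has $\|\cdot\|_n$-norm $O(n^{-\theta})$. Proposition~\ref{prop:holder} applies to $f-p$, for any representative of $p$ in $\Gamma_r$.
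\end{proof}

\section{Construction of the counterexample}

\subsection{Outline of the proof}
We pass to a skew product over a rotation and test its Birkhoff sums on exponentials $e^{-zx}$. A Birkhoff sum then becomes a row vector depending holomorphically on $z$. After a long repetition of $\beta$, this vector is large and close in direction to a fixed vector $\mathbf e(z)$. The block $\gamma$ cancels the leading term at $z=0$, but not the next one (\S\ref{sec:blocks}). As a result, each use of $\gamma$ multiplies the limiting direction by $z$ (\S\ref{sec:shift}). This produces arbitrarily many independent large Birkhoff sums (\S\ref{sec:end}).

\subsection{The surface}\label{sec:surface}
On $\Omega=\{1,2\}\times\mathbb Z/3\mathbb Z$ consider the permutations
\[
\sigma_a(h,k)=(3-h,k),\qquad \sigma_b(1,k)=(1,k),\qquad \sigma_b(2,k)=(2,k+1).
\]
Glue six unit squares indexed by $\Omega$, horizontally by $\sigma_a$ and vertically by $\sigma_b$. The surface is connected. The commutator of $\sigma_a$ and $\sigma_b$ is a product of two $3$-cycles. So the vertices form two cone points of angle $6\pi$, and the genus is three.

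Let $R$ be the rotation of $J=[-1,\alpha)$ given by $x\mapsto x+\alpha$ on $[-1,0)$ and $x\mapsto x-1$ on $[0,\alpha)$. Put $\sigma_x=\sigma_a$ on the first interval and $\sigma_x=\sigma_b$ on the second. The return map of the flow of slope $\alpha$ to the six descending diagonals is
\[
\widehat T(x,i)=(Rx,\sigma_xi),\qquad (x,i)\in J\times\Omega .
\]
Let $T_\alpha$ be the return map of $\widehat T$ to one copy of $J$, rescaled to $[0,1)$.

Since $\alpha$ is irrational, there are no saddle connections in this direction. So the flow is minimal, the return times are bounded, and $T_\alpha$ has no connections. Its six singular points come from the six incoming separatrices.

The endpoints of $\Pp_n(T_\alpha)$ project to distinct points of an orbit segment of $R$ of length $O(n)$. Since $\alpha$ has bounded partial quotients, they are at distance at least $1/(Cn)$ from each other. Conversely, every interval of length $C/n$ contains a point which reaches $0$ under $R$ in fewer than $n$ steps, and every point of $\{0\}\times\Omega$ lies on a separatrix. Hence $T_\alpha$ has bounded type.

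For a function $F$ on $J\times\Omega$, let $\bb(F)$ be the supremum of the moduli of all its Birkhoff sums.

\begin{lemma}\label{lem:reduce}
If $\B^0(T_\alpha)$ has finite codimension, there are an integer $c\ge1$ and a subspace of $\C^\infty(\widehat T)$ of codimension at most $c$ on which $\bb(F)\le c\|F\|_{\C^c}$.
\end{lemma}
\begin{proof}
Summing $F$ up to the first return gives a function $F^\flat\in\C^\infty(T_\alpha)$. We have $\|F^\flat\|_{\C^k}\lesssim\|F\|_{\C^k}$ and $\bb(F)\le\bb(F^\flat)+O(\|F\|_\infty)$. Take the subspace $\{F:\pi F^\flat=0\}$, with $\pi$ given by Lemma~\ref{lem:proj} for $j=0$.
\end{proof}

\subsection{Commuting pairs and Birkhoff sums}\label{sec:pairs}
Let $\zeta$ be a primitive cube root of unity, and let
\[
A=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\0&\zeta\end{pmatrix}.
\]
For $\xi=(s,t)\in\mathbb C^2$ near $0$, let $H_\xi^\zeta$ be the vector space of pairs of affine maps of $\mathbb C^2$
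\[
\mathbf a(w)=e^sAw+p,\qquad \mathbf b(w)=e^tBw+q
\]
which \emph{commute at the origin}, that is, $\mathbf{ab}(0)=\mathbf{ba}(0)$. Write $p=(X,p_1)$ and $q=(Y+q_1,Y-q_1)$. The condition $(e^tB-1)p=(e^sA-1)q$ determines $p_1$ and $q_1$ holomorphically:
\begin{equation}\label{eq:pq}
p_1=\frac{2sY-tX}{\zeta-1}+O(\xi^2),\qquad q_1=\frac{sY-tX}{2}+O(\xi^2).
\end{equation}
We use $(X,Y)$ as coordinates on $H^\zeta_\xi$.

\smallskip
\noindent{\it Moves.}
An integer $n$ acts on pairs by the move $(\mathbf u,\mathbf v)\mapsto(\mathbf u^n\mathbf v,\mathbf u)$. This is a linear isomorphism between spaces of pairs commuting at the origin, and it acts on exponents by $(s,t)\mapsto(ns+t,s)$. A word acts by its digits, from left to right.

We have $A^2=B^3=(AB)^6=1$. So $\beta$ fixes the pair $(A,B)$, while $\gamma$ acts by
\[
(A,B)\mapsto(AB,A)\mapsto(B^{-1},AB)\mapsto(B^{-1}AB,B^{-1}).
\]
After each $\gamma$ we conjugate by $B$, which turns the last pair into $(A,B^{-1})$. This conjugation commutes with the moves and preserves the first coordinate. With this convention $\beta$ preserves $\zeta$, and $\gamma$ replaces $\zeta$ by $\bar\zeta$. A concatenation $\omega$ of blocks acts in the coordinates $(X,Y)$ by an invertible matrix $M_\omega(\xi)$, holomorphic near $0$. We treat both values of $\zeta$ at once and usually omit $\zeta$ from the notation.

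\smallskip
\noindent{\it Pull-backs.}
Put $\ell(\alpha)=(\alpha,-1)$. If the expansion of $\alpha$ is $\omega$ followed by that of $\alpha'$, then $\omega$ sends $\ell(\alpha)$ to $\varrho\,\ell(\alpha')$, for some real $\varrho\ne0$. Fix $r\ge1$, and let $\mathcal J$ be the space of row vectors with two entries in $\mathbb C[z]/(z^{r+1})$. We define
\[
(\omega^*y)(z):=y(\varrho z)\,M_\omega(z\ell(\alpha)),\qquad y\in\mathcal J .
\]
This automorphism of $\mathcal J$ depends continuously on $\alpha'$, and $\omega^*(zy)=\varrho z\,\omega^*y$. We call the vectors $\omega^*\big(e^{-z\alpha'}(1,0)\big)$, for all such decompositions, the \emph{Birkhoff covectors} of $\alpha$.

Let $\mathbf x$ be a column vector of two polynomials of degree at most $r$. For $y\in\mathcal J$, let $\langle y,\mathbf x\rangle$ be the coefficient of $z^r$ in $y\mathbf x$. This pairing is non-degenerate.

\begin{lemma}\label{lem:test}
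There is a linear map $\mathbf x\mapsto F_{\mathbf x}\in\C^\infty(\widehat T)$, bounded in each $\C^k$ norm uniformly in $\alpha$, such that $|\langle y,\mathbf x\rangle|\le\bb(F_{\mathbf x})$ for every Birkhoff covector $y$ of $\alpha$.
\end{lemma}
\begin{proof}
Let $(\mathbf a,\mathbf b)\in H_{z\ell(\alpha)}$ have coordinates $\mathbf x(z)$ and translation parts $p(z),q(z)$. Put
\[
f_z(x)=e^{-zRx}p(z)\ \text{ on }[-1,0),\qquad f_z(x)=e^{-zRx}q(z)\ \text{ on }[0,\alpha).
\]
Let $\rho_x=A$ on the first interval and $\rho_x=B$ on the second. Along an orbit $x_i=R^ix_0$, induction on $n$ gives
\begin{equation}\label{eq:twisted}
\sum_{i<n}\rho_{x_{n-1}}\cdots\rho_{x_{i+1}}f_z(x_i)=e^{-zx_n}\mathbf w(0),
\end{equation}
where $\mathbf w$ is the composition of $\mathbf a$ and $\mathbf b$ prescribed by the itinerary.

For $v\in\mathbb C^2$ define a function on $\Omega$ by $\hat v(h,k)=\zeta^{-k}v_h$. Then $\widehat{\rho_xv}\circ\sigma_x=\hat v$. Let $f$ be the coefficient of $z^r$ in $f_z$, and put $F_{\mathbf x}(x,i)=\widehat{f(x)}(\sigma_xi)$. The coefficient of $z^r$ in each coordinate of \eqref{eq:twisted} is then a Birkhoff sum of $F_{\mathbf x}$.

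The moves given by the digits of $\alpha$ are those of the continued fraction induction of $R$ around $0$. After $\omega$, the first word of the pair is therefore the itinerary of the points on one side of $0$, and it translates them by $\varrho\alpha'$. Let $x_0$ tend to $0$ from that side. The first coordinate of \eqref{eq:twisted} tends to $e^{-\varrho z\alpha'}(1,0)M_\omega(z\ell(\alpha))\mathbf x(z)$, which is $y(z)\mathbf x(z)$.
\end{proof}

\subsection{The two blocks}\label{sec:blocks}
The block $\beta$ acts on exponents by $Q(s,t)=(7s+3t,2s+t)$. Put $t'=2s+t$, and let $(X',Y')$ be the image of $(X,Y)$. Applying the two moves, and using \eqref{eq:pq} for the intermediate pair $(\mathbf a,\mathbf a^2\mathbf b)$, we get
\begin{equation}\label{eq:beta}
\begin{aligned}
Y'&=\tfrac12(1+e^s)(X+p_1)+e^{2s}Y,\\
X'&=e^{3t'}X+(1+e^{t'}+e^{2t'})\big(Y'+\tfrac12(sY'-t'X)\big)+O(\xi^2).
\end{aligned}
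\end{equation}
In particular $M_\beta(0)=\left(\begin{smallmatrix}4&3\\1&1\end{smallmatrix}\right)$. The eigenvalues of $M_\beta(0)$ are $\mu^{\pm1}$ and those of $Q$ are $\lambda^{\pm1}$, where
\begin{equation}\label{eq:overlap}
\mu=\tfrac12(5+\sqrt{21}),\qquad\lambda=4+\sqrt{15},\qquad \lambda<\mu^2<\lambda^2 .
\end{equation}

Each eigenline of $M_\beta(0)$ extends uniquely to a line field which is invariant to first order. In other words, there are unique vectors $\mathbf v_\pm(\xi)=(m_\pm(\xi),1)^{\mathsf T}$, affine in $\xi$, with
\begin{equation}\label{eq:inv}
M_\beta(\xi)\mathbf v_\pm(\xi)=(\mu^{\pm1}+O(\xi))\,\mathbf v_\pm(Q\xi)+O(\xi^2).
\end{equation}
Indeed, the linear part of $m_\pm$ solves an equation $dm_\pm\circ Q-\mu^{\mp2}dm_\pm=(\text{a given linear form})$, and $\mu^{\mp2}$ is not an eigenvalue of $Q$. We write $m_0:=m_+(0)=\mu-1>0$.

The vector
\[
(w_1,w_2):=\mathbf{ab}(0)=\big(X+e^s(Y-q_1),\ p_1+e^s(Y+q_1)\big)
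\]
is a second system of coordinates on $H_\xi$. Let $\Theta(\xi)$ be the value of $w_1/w_2$ on $\mathbf v_+(\xi)$, so that $\Theta(0)=\mu$.

\begin{lemma}[Non-degeneracy]\label{lem:theta}
We have $d_0\Theta(1,-1)\ne0$.
\end{lemma}
\begin{proof}
We take $\xi$ real and follow imaginary parts. Put $\vartheta=\Ima\frac1{\zeta-1}\neq0$ and $\phi(s,t)=2s-m_0t$. By \eqref{eq:pq}, on $\mathbf v_+(\xi)$ we have $\Ima p_1=\vartheta\phi(\xi)$ and $\Ima q_1=0$ to first order.

By \eqref{eq:beta}, the slope $m=X/Y$ is sent to $3+m/(1+m+p_1)$, up to a real first order term and $O(\xi^2)$. So the linear form $\psi$ defined by $\Ima m_+=-\vartheta\psi$ satisfies
\[
\psi\circ Q=\mu^{-2}(\psi+m_0\phi),\qquad\text{whence}\qquad
\psi=m_0\sum_{k\ge1}\mu^{-2k}\,\phi\circ Q^{-k}.
\]
The series converges by \eqref{eq:overlap}. The map $Q^{-1}(s,t)=(s-3t,7t-2s)$ preserves the quadrant $s>0>t$, on which $\phi>0$. Hence $\psi(1,-1)>0$. Finally
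\[
\Ima d_0\Theta=\Ima dm_+-\mu\Ima dp_1=-\vartheta(\psi+\mu\phi),
\]
which does not vanish at $(1,-1)$.
\end{proof}

\begin{lemma}[Effect of $\gamma$]\label{lem:gamma}
Let $\xi=z(s,t)$ with $s+t\neq0$, and let $\gamma\xi$ be the image of $\xi$ under $\gamma$. The determinant of the two vectors $M_\gamma(\xi)\mathbf v^\zeta_+(\xi)$ and $\mathbf v^{\bar\zeta}_-(\gamma\xi)$ has a simple zero at $z=0$.
\end{lemma}
\begin{proof}
We compare $\gamma$ with $\gamma_0=(1,-1,4)$, which acts by $(u,v)\mapsto(v^{-4}uv,v^{-1})$. On pairs in any group we have
\begin{equation}\label{eq:reverse}
\beta\gamma_0\beta=\gamma_0 .
\end{equation}
To check this, put $V=u^2v$ and note that $V^{-1}uV=v^{-1}uv$. The three words act by
\[
(u,v)\mapsto(V^3u,V)\mapsto(V^{-1}uV,V^{-1})\mapsto(v^{-4}uv,v^{-1}).
\]
Like $\gamma$, the word $\gamma_0$ sends $(A,B)$ to $(B^{-1}AB,B^{-1})$, and we follow it by the same conjugation. By \eqref{eq:reverse} it conjugates the action of $\beta$ for $\zeta$ to the inverse of the action of $\beta$ for $\bar\zeta$. By uniqueness in \eqref{eq:inv}, it sends the line field $\mathbf v_+^\zeta$ to the line field $\mathbf v_-^{\bar\zeta}$, to first order.

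After the first digit of $\gamma$, the pair is $(\mathbf k,\mathbf a)$ with $\mathbf k=\mathbf{ab}$. Applying the digit $5$ to it is the same as applying the digit $-1$ to $(\mathbf k,\mathbf k^6\mathbf a)$. This last pair commutes at the origin, and the linear part of $\mathbf k^6$ is the scalar $e^{6z(s+t)}$. So $\gamma$ is the composition of an isomorphism
\[
H_\xi\longrightarrow H_{\xi'},\qquad \xi'=\xi+6z(s+t)(1,-1),
\]
followed by $\gamma_0$. This isomorphism leaves $\mathbf k$ unchanged, so it is the identity in the coordinates $(w_1,w_2)$.

Modulo $z^2$, the determinant is therefore a non-zero multiple of
\[
\Theta(\xi')-\Theta(\xi)=6z(s+t)\,d_0\Theta(1,-1).
\]
We conclude by Lemma~\ref{lem:theta}.
\end{proof}

\subsection{Raising the order of an obstruction}\label{sec:shift}
Let $\alpha_*$ have expansion $\beta^\infty$, so that $Q\ell(\alpha_*)=\lambda^{-1}\ell(\alpha_*)$. The pull-back by $\beta$ at $\alpha_*$ is
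\[
(Ly)(z)=y(z/\lambda)M_\beta(z\ell(\alpha_*)).
\]
It is block triangular on $\mathcal J$, with eigenvalues $\mu^{\pm1}\lambda^{-j}$, $0\le j\le r$. These are distinct by \eqref{eq:overlap}. Let $\mathbf e=\mathbf e^\zeta$ be an eigenvector for $\mu$. Then $\mathbf e(0)$ is a non-zero left eigenvector of $M_\beta(0)$ for $\mu$, so $\mathbf e(0)\mathbf v_+(0)\ne0$. Moreover $z^j\mathbf e$ is an eigenvector of $L$ for $\mu\lambda^{-j}$.

The function $g(z)=\mathbf e(z)\mathbf v_-(z\ell(\alpha_*))$ satisfies $\mu g(z)=(\mu^{-1}+O(z))g(z/\lambda)$ modulo $z^2$, by \eqref{eq:inv}. Comparing coefficients, we get
\begin{equation}\label{eq:kill}
\mathbf e(z)\,\mathbf v_-(z\ell(\alpha_*))=O(z^2).
\end{equation}

\begin{proposition}\label{prop:shift}
Let $\alpha_k$ have expansion $\beta^k\gamma\beta^\infty$. As $k\to\infty$:
\begin{itemize}
\item[(a)] the Birkhoff covector of $\alpha_k$ given by the prefix $\beta^k$ tends to infinity in norm, and its direction tends to $[\mathbf e^\zeta]$;
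\item[(b)] for $j<r$, the direction of $(\beta^k\gamma)^*(z^j\mathbf e^{\bar\zeta})$, computed at $\alpha_k$, tends to $[z^{j+1}\mathbf e^\zeta]$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $L_k$ be the pull-back by $\beta$ from $\alpha_k$ to $\alpha_{k+1}$, and let $\varrho_k$ be its scaling factor. Then $L_k\to L$ and $\varrho_k\to1/\lambda$, so Poincar\'e's theorem (\S\ref{sec:poincare}) applies to the recurrence $y_{k+1}=L_ky_k$. Put $g_k(z)=y_k(z)\mathbf v_+(z\ell(\alpha_k))$. By \eqref{eq:inv},
\begin{equation}\label{eq:gk}
g_{k+1}(z)=(\mu+O(z))\,g_k(\varrho_kz)\pmod{z^2}.
\end{equation}

For (a), take $y_0=e^{-z\alpha_0}(1,0)$. Then $g_k(0)=m_0\mu^k$. The growth rate of $y_k$ is thus the top eigenvalue $\mu$, and $[y_k]\to[\mathbf e]$.

For (b), it suffices to treat $j=0$, since pull-backs commute with multiplication by $z$ up to scalars. Take $y_0=\gamma^*\mathbf e^{\bar\zeta}$. By \eqref{eq:kill} and Lemma~\ref{lem:gamma}, we have $g_0=\kappa z$ modulo $z^2$, with $\kappa\ne0$. Then \eqref{eq:gk} gives
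\[
g_k=\kappa\,\mu^k\varrho_0\cdots\varrho_{k-1}\,z\pmod{z^2}.
\]
So the growth rate of $y_k$ is at least $\mu/\lambda$. Since $\mu^{-1}<\mu/\lambda$, the limiting eigenline is $[\mathbf e]$ or $[z\mathbf e]$. The first is impossible, because $y_k(0)\mathbf v_+(0)=0$ for all $k$.
\end{proof}

\begin{lemma}\label{lem:many}
Let $0\le c\le r$, $\eta>0$ and $n_0,\Lambda\ge1$. For either value of $\zeta$, there is a concatenation of blocks $\omega$, beginning with $\beta^{n_0}$, with the following property. Every $\alpha\in\K$ beginning with $\omega$ has Birkhoff covectors $y_0,\dots,y_c$ such that $\|y_j\|\ge\Lambda$ and $[y_j]$ is within $\eta$ of $[z^j\mathbf e^\zeta]$.
\end{lemma}
\begin{proof}
We argue by induction on $c$. By Proposition~\ref{prop:shift}, we can fix $k\ge n_0$ such that two things hold at $\alpha_k$. First, the Birkhoff covector of the prefix $\beta^k$ has norm greater than $2\Lambda$ and direction within $\eta/2$ of $[\mathbf e^\zeta]$. Second, $(\beta^k\gamma)^*$ sends $[z^j\mathbf e^{\bar\zeta}]$ within $\eta/2$ of $[z^{j+1}\mathbf e^\zeta]$, for each $j<c$.

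Take $\omega=\beta^k\gamma\omega'$. If $c=0$, let $\omega'=\beta^{n_0'}$. Otherwise let $\omega'$ be given by the statement for $c-1$ and $\bar\zeta$, with parameters $\eta',n_0',\Lambda'$.

If $n_0'$ is large, every $\alpha$ beginning with $\omega$ is close to $\alpha_k$. By continuity, the prefix $\beta^k$ provides $y_0$. Pull-backs of Birkhoff covectors are Birkhoff covectors. So if moreover $\eta'$ is small and $\Lambda'$ is large, pulling back by $\beta^k\gamma$ the $c$ covectors provided by $\omega'$ gives $y_1,\dots,y_c$.
\end{proof}

\subsection{Conclusion}\label{sec:end}

\begin{proof}[Proof of Theorem B]
The first assertion was proved in \S\ref{sec:surface}. For $c\ge1$, let $\mathcal G_c$ be the set of $\alpha\in\K$ for which no subspace of codimension at most $c$ satisfies $\bb(F)\le c\|F\|_{\C^c}$. By Lemma~\ref{lem:reduce} and Baire's theorem, it suffices to show that each $\mathcal G_c$ contains an open dense subset of $\K$.

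Take $r=c$, and let $\omega_0$ be any finite concatenation of blocks. With tail $\alpha_*$, the vectors $\omega_0^*(z^j\mathbf e)$, $0\le j\le c$, are linearly independent. Given $\Lambda_0$, apply Lemma~\ref{lem:many} with $\eta$ small and $n_0,\Lambda$ large, and pull back by $\omega_0$. We obtain a word $\omega$ such that every $\alpha\in\K$ beginning with $\omega_0\omega$ has Birkhoff covectors $y_0,\dots,y_c$ with
\[
\Big\|\sum_ja_jy_j\Big\|\ge\Lambda_0\max_j|a_j|\qquad\text{for all } (a_j)\in\mathbb C^{c+1}.
\]
By duality, there is a space of dimension $c+1$ of vectors $\mathbf x$ on which $\max_j|\langle y_j,\mathbf x\rangle|\gtrsim\Lambda_0\|\mathbf x\|$. By Lemma~\ref{lem:test}, on this space
\[
\bb(F_{\mathbf x})\gtrsim\Lambda_0\|\mathbf x\|\gtrsim\Lambda_0\|F_{\mathbf x}\|_{\C^c},
\]
with constants depending only on $c$.

For $\Lambda_0$ large, the functions $F_{\mathbf x}$ thus form a space of dimension $c+1$ whose non-zero elements satisfy $\bb(F)>c\|F\|_{\C^c}$. Such a space meets every subspace of codimension at most $c$ non-trivially. Hence the cylinder of $\omega_0\omega$ lies in $\mathcal G_c$. Since $\omega_0$ was arbitrary, the proof is complete.
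\end{proof}

\end{document}
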